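\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{remark}[lem]{Remark}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\oo}{\mathcal{O}_K}

\begin{document}
\title{Surface subgroups of lattices over non-archimedean local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a non-archimedean local field. We prove that every cocompact lattice in $\SL_d(K)$ with $d\ge 10$, or in any simple algebraic group of $K$-rank at least $10$, contains an undistorted closed surface group. The main step is a non-archimedean counterpart of the Ehrenpreis conjecture: every homomorphism from a surface group to a linear algebraic group over $K$ can be perturbed, on a subgroup of finite index, into any given cocompact lattice. The proof is a finite counting argument, and uses neither mixing nor arithmeticity.
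\end{abstract}
\maketitle

\section{Introduction}

Whether a lattice contains the fundamental group of a closed hyperbolic surface is a much-studied question for real Lie groups. Kahn and Markovic showed that every cocompact lattice in $\PSL_2(\mathbb C)$ does \cite{KM1}, and their method has been extended to many other real groups \cite{H,KLM}.

Here we consider this question over a non-archimedean local field $K$. We write $\oo$ for the valuation ring, $\pi$ for a uniformiser and $q=|\pi|^{-1}$ for the size of the residue field. A \emph{surface group} is the fundamental group of a closed orientable surface of genus at least two.

In rank one there are no discrete surface groups. A finitely generated discrete subgroup acts properly on the Bruhat--Tits tree, and is therefore virtually free \cite{I,S}. Conder and Schillewaert \cite{CS} use this action to classify discrete two-generator subgroups of $\PSL_2(K)$, including the two-generated lattices. Beyond rank one, discrete surface groups have been sought in products of trees and of $p$-adic groups \cite{BFMvL,Bu,FLSS}. We know of no earlier result which places one in a cocompact lattice of a simple $p$-adic group. Our main theorem does so for every such lattice, once the rank is large enough.

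\begin{thm}\label{main}
Let $\bG$ be an absolutely almost simple algebraic group over a non-archimedean local field $K$. Suppose that $\bG$ has $K$-rank at least $10$, or that its simply connected cover is $\SL_{10}$. Then every cocompact lattice in $\bG(K)$ contains an undistorted surface group.

In particular, this holds for $\SL_d(K)$ and $\PGL_d(K)$ whenever $d\ge 10$.
\end{thm}

\begin{remark}
If $K$ has characteristic $0$, then every lattice in $\bG(K)$ is cocompact \cite{Ta}, so Theorem \ref{main} applies to all lattices. We do not settle the remaining groups of rank between $2$ and $9$, or products of groups of rank one.
\end{remark}

Theorem \ref{main} is deduced from an approximation theorem which holds in every rank. Let $\rho$ be a homomorphism from a group $\Sigma$ to a topological group $G$, let $S\subseteq\Sigma$ be finite, and let $U$ be a neighbourhood of $1$ in $G$. An \emph{$(S,U)$-perturbation} of $\rho$ is a map $f:\Sigma\to G$ such that
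\[
f(\gamma s)\in f(\gamma)\rho(s)U\qquad(\gamma\in\Sigma,\ s\in S).
\]
We say that $f$ is \emph{virtually in} a subgroup $\Lambda\le G$ if there are a subgroup $\Sigma_0\le\Sigma$ of finite index and a homomorphism $\varphi:\Sigma_0\to\Lambda$ with $f(\delta\gamma)=\varphi(\delta)f(\gamma)$ for all $\delta\in\Sigma_0$ and $\gamma\in\Sigma$.

\begin{thm}\label{perturb}
Let $\bG$ be a smooth linear algebraic group over $K$, and let $\Lambda$ be a cocompact lattice in $G=\bG(K)$. Let $\Sigma$ be a surface group and let $\rho:\Sigma\to G$ be any homomorphism. Then for every finite set $S\subseteq\Sigma$ and every neighbourhood $U$ of $1$ in $G$, there is an $(S,U)$-perturbation of $\rho$ which is virtually in $\Lambda$.
\end{thm}

\begin{remark}
This notion of perturbation is essentially due to Bowen \cite{Bo}, who proved the corresponding statement for free groups, in any unimodular locally compact metrisable group. For a Fuchsian surface group and $G=\PSL_2(\mathbb R)$, the statement is a form of the Ehrenpreis conjecture, proved in \cite{KM2}.

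Like Kahn and Markovic, we build a closed surface by matching pieces in equal numbers. Their counts come from exponential mixing and are only approximately equal. Our pieces are polygons, and we count them using linear equations in a finite abelian group, so that the numbers agree exactly.
\end{remark}

To apply Theorem \ref{perturb}, we need a homomorphism whose small perturbations all remain injective. We obtain one from a ten-dimensional representation of the reflection group of a right-angled pentagon. This is the only place where the bound on the rank is used.

\smallskip
{\bf Outline of paper:} In Section \ref{sec:finite}, we reduce Theorem \ref{perturb} to the construction of a finite $\Sigma$-set. In Section \ref{sec:sides}, we attach compact open subgroups to the sides of a fundamental polygon, and in Section \ref{sec:glue} we use them to construct the finite set. Section \ref{sec:pentagon} treats the pentagon group. We prove both theorems in Section \ref{sec:proofs}, and give examples in Section \ref{sec:examples}.

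\section{Perturbations and finite actions}\label{sec:finite}

Groups act on the right, and $[a,b]=aba^{-1}b^{-1}$. Our first lemma allows us to change generators and to pass to subgroups of finite index.

\begin{lem}\label{extend}
Let $\rho$ be a homomorphism from $\Sigma$ to a topological group. Let $\Sigma_1\le\Sigma$ have finite index and finite generating set $S_1$, and let $\mathcal R\ni1$ be a set of right coset representatives. For all $S$ and $U$ there is a neighbourhood $U_1$ of $1$ with the following property. If $f$ is an $(S_1,U_1)$-perturbation of $\rho|_{\Sigma_1}$, then
\[
f(\gamma r)=f(\gamma)\rho(r)\qquad(\gamma\in\Sigma_1,\ r\in\mathcal R)
\]
extends $f$ to an $(S,U)$-perturbation of $\rho$. If $f$ is virtually in $\Lambda$, then so is this extension.
\end{lem}

\begin{proof}
For $r\in\mathcal R$ and $s\in S$, write $rs=\eta r'$ with $\eta\in\Sigma_1$ and $r'\in\mathcal R$. Fix a word in $S_1^{\pm1}$ for each of these finitely many elements $\eta$. Following this word shows that $f(\gamma)^{-1}f(\gamma\eta)$ is close to $\rho(\eta)$, uniformly in $\gamma$, when $U_1$ is small. Hence
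\[
f(\gamma r)^{-1}f(\gamma rs)=\rho(r)^{-1}f(\gamma)^{-1}f(\gamma\eta)\rho(r')
\]
is close to $\rho(s)$. The last statement is immediate.
\end{proof}

Until the end of Section \ref{sec:glue}, let $G$ and $\Lambda$ be as in Theorem \ref{perturb}, and put $X=\Lambda\backslash G$. Since $X$ is compact and $\Lambda$ is discrete, there is a neighbourhood $U_0$ of $1$ in which no non-trivial element fixes a point of $X$. The space $X$ carries a $G$-invariant probability measure. A compact open subgroup contained in $U_0$ acts freely on $X$, with finitely many orbits, all of the same measure.

\begin{lem}\label{cocycle}
Let $\Sigma=\langle S\mid R\rangle$ be a finite presentation, let $\rho:\Sigma\to G$ be a homomorphism, and let $U$ be sufficiently small. Suppose that there are a non-empty finite $\Sigma$-set $Y$ and a map $x:Y\to X$ with
\[
x(ys)\in x(y)\rho(s)U\qquad(y\in Y,\ s\in S).
\]
Then $\rho$ has an $(S,U)$-perturbation which is virtually in $\Lambda$.
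\end{lem}

\begin{proof}
Choose $g(y,s)\in\rho(s)U$ with $x(ys)=x(y)g(y,s)$. Extend $g$ to the free group on $S$ by the rule $g(y,\gamma\gamma')=g(y,\gamma)g(y\gamma,\gamma')$. For a relator $r\in R$, the element $g(y,r)$ fixes $x(y)$ and lies in $U_0$ when $U$ is small, so it is trivial. Thus $g$ descends to $Y\times\Sigma$.

Fix $y_0\in Y$ and $f_0\in G$ with $x(y_0)=\Lambda f_0$. Then $f(\gamma)=f_0\,g(y_0,\gamma)$ is an $(S,U)$-perturbation of $\rho$, and $\Lambda f(\gamma)=x(y_0\gamma)$. If $\delta$ stabilises $y_0$, then $\varphi(\delta)=f(\delta)f_0^{-1}$ lies in $\Lambda$ and $f(\delta\gamma)=\varphi(\delta)f(\gamma)$. This identity also shows that $\varphi$ is a homomorphism on the stabiliser of $y_0$.
\end{proof}

The next lemma is Lax's method of approximating a measure-preserving map by a permutation \cite{L}.

\begin{lem}\label{hall}
Let $Q\subseteq U_0$ be a compact open subgroup, let $\Omega=X/Q$, and let $g\in G$. There is a permutation $\alpha$ of $\Omega$ such that the subsets $\omega g$ and $\omega\alpha$ of $X$ intersect, for every $\omega\in\Omega$.
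\end{lem}

\begin{proof}
The $Q$-orbits have equal measure, so the image under $g$ of a union of $k$ orbits meets at least $k$ orbits. Now apply Hall's marriage theorem.
\end{proof}

We also need a standard fact about extending covers from the boundary of a surface; compare \cite[Lemma 3.2]{N}.

\begin{lem}\label{lift}
Let $\alpha,\beta$ be permutations of a finite set $\Omega$, and let $p:Y\to\Omega$ be a map whose fibres all have the same finite size. Let $\nu$ be a permutation of $Y$ with $p(y\nu)=p(y)[\alpha,\beta]$ for all $y$. After replacing $(Y,p,\nu)$ by the disjoint union of two copies of itself, there are permutations $\tilde\alpha,\tilde\beta$ of $Y$ such that
\[
p(y\tilde\alpha)=p(y)\alpha,\qquad p(y\tilde\beta)=p(y)\beta,\qquad[\tilde\alpha,\tilde\beta]=\nu .
\]
\end{lem}

\begin{proof}
Let $Z$ be a one-holed torus, with base point on its boundary. The pair $(\alpha,\beta)$ defines a finite cover $\hat Z\to Z$, and $\nu$ defines a cover of $\partial\hat Z$ of constant degree. It suffices to extend the latter to a cover of $\hat Z$, since its monodromy over $Z$ then gives $\tilde\alpha$ and $\tilde\beta$.

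Each component of $\hat Z$ has genus $k\ge1$, because capping off its boundary gives a branched cover of a torus. Its fundamental group has a presentation
\[
\langle a_1,b_1,\dots,a_k,b_k,d_1,\dots,d_m\mid[a_1,b_1]\cdots[a_k,b_k]=d_1\cdots d_m\rangle,
\]
where the $d_i$ represent the boundary curves. Send each $d_i$ to the monodromy of the given cover over that curve. These permutations are even, since we took two copies. Every even permutation of a finite set is a commutator of two permutations \cite{O}. We may therefore satisfy the relation by choosing the images of $a_1$ and $b_1$, and sending the other $a_i$ and $b_i$ to the identity.
\end{proof}

\section{Compact open subgroups along the sides of a polygon}\label{sec:sides}

In this section and the next, $\Sigma$ is a surface group of genus $h+1$, where $h\ge\max\{1,\dim\bG\}$, and $\rho:\Sigma\to G$ is a homomorphism. Fix an embedding $\bG\le\GL_N$, and let $\g\subseteq M_N(K)$ be the Lie algebra of $\bG$.

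A \emph{marking} of $\Sigma$ is a choice of generators $a,b,s_1,t_1,\dots,s_h,t_h$ with the single defining relation
\begin{equation}\label{rel}
[a,b]=[s_1,t_1]\cdots[s_h,t_h].
\end{equation}
Put $E=\{s_1,t_1,\dots,s_h,t_h\}$ and $n=4h$. Write the right-hand side of \eqref{rel} as a word $l_1\cdots l_n$ in $E^{\pm1}$, and let $w_i=\rho(l_1\cdots l_i)$. Thus $w_0=1$ and $w_n=\rho([a,b])$.

We picture a polygon with corners $0,\dots,n$. For $1\le i\le n$, side $i$ runs from corner $i-1$ to corner $i$ and carries the letter $l_i$. One further side joins corner $0$ to corner $n$. Define $e(i)\in E$ and $g_i\in G$ by
\[
g_i=w_{i-1}\ \text{ if } l_i=e(i),\qquad\qquad g_i=w_i\ \text{ if } l_i=e(i)^{-1}.
\]
Each $e\in E$ equals $e(i)$ for exactly two values of $i$.

\begin{lem}\label{lattices}
There are a marking of $\Sigma$ and $\oo$-lattices $L_e$ of full rank in $\g$, for $e\in E$, such that the lattices $L_i=\Ad(g_i)L_{e(i)}$ satisfy
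\[
L_i\subseteq\sum_{k\ne i}L_k\qquad(1\le i\le n).
\]
\end{lem}

\begin{proof}
Start with any marking, and put $z_j=[s_1,t_1]\cdots[s_{j-1},t_{j-1}]$. For $i=4j-3,\dots,4j$, the elements $g_i$ are the images under $\rho$ of
\[
z_j,\qquad z_js_j,\qquad z_js_jt_js_j^{-1},\qquad z_j[s_j,t_j].
\]
Set $u_j=z_js_jt_js_j^{-1}z_j^{-1}$ and $v_j=z_js_j[s_j,t_j]^{-1}z_j^{-1}$. Choosing the lattices $L_e$ is then the same as choosing $L_1,\dots,L_n$ subject to
\begin{equation}\label{pair}
L_{4j-1}=\Ad\rho(u_j)\,L_{4j-3},\qquad L_{4j-2}=\Ad\rho(v_j)\,L_{4j}.
\end{equation}
Replacing $s_j$ by $s_jt_j^m$ is a Dehn twist, and gives another marking with the same commutators. It replaces $v_j$ by $u_j^mv_j$, and does not change any $u_k$, or any $v_k$ with $k\ne j$.

An invertible linear map $T$ of $\g$ gives a $T$-invariant decomposition $\g=\g^-(T)\oplus\g^0(T)\oplus\g^+(T)$, according to whether the eigenvalues have absolute value less than, equal to or greater than $1$. Since $\g^+(T^{-1})=\g^-(T)$, no proper subspace of $\g$ contains both $\g^0(T)+\g^+(T)$ and $\g^0(T^{-1})+\g^+(T^{-1})$. As $h\ge\dim\g$, we can therefore choose signs $\varepsilon_1,\dots,\varepsilon_h$ in turn so that the maps $T_j=\Ad\rho(u_j)^{\varepsilon_j}$ satisfy
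\[
\g=\sum_{j=1}^h\big(\g^0(T_j)+\g^+(T_j)\big).
\]
Choose lattices $N_j^0$ in $\g^0(T_j)$ and $N_j^+$ in $\g^+(T_j)$, of full rank in these subspaces, with $T_jN_j^0=N_j^0$ and $T_j^{-1}N_j^+\subseteq N_j^+$. Then $M=\sum_j(N_j^0+N_j^+)$ has full rank in $\g$. We now treat each $j$ separately.

Take a full lattice $R_j$ so small that $R_j+T_j^{-1}R_j\subseteq M$. Let $L_{4j-3}$ and $L_{4j-1}$ be
\[
N_j^0+N_j^++R_j\qquad\text{and}\qquad T_j^{-1}(N_j^0+N_j^++R_j),
\]
in the order which makes \eqref{pair} hold. Both lie in $M$ and contain $N_j^0$, and one of them contains $N_j^+$.

Next, $T_j^{-m}$ tends to $0$ on $\g^+(T_j)$ as $m\to\infty$. So for large $m$ the map $T_j'=\Ad\rho(v_j)^{-1}\,T_j^{-m}$ sends $N_j^+$ into $M$. Replace $s_j$ by $s_jt_j^{\varepsilon_jm}$, so that $T_j'=\Ad\rho(v_j)^{-1}$ for the new $v_j$. Take a full lattice $R_j'$ with $R_j'+T_j'R_j'\subseteq M$, and put
\[
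L_{4j-2}=N_j^++R_j',\qquad L_{4j}=T_j'L_{4j-2}.
\]

Now \eqref{pair} holds and every $L_i$ lies in $M$. Each $N_j^0$ and each $N_j^+$ lies in at least two of the $L_i$. Hence $\sum_{k\ne i}L_k=M$ for every $i$.
\end{proof}

We fix this marking from now on, and pass from the Lie algebra to the group.

\begin{prop}\label{groups}
Every neighbourhood of $1$ in $G$ contains compact open subgroups $B$, $P$ and $A_e$, for $e\in E$, such that the groups $A_i=g_iA_{e(i)}g_i^{-1}$ have the following properties:
\begin{enumerate}[label=$(\arabic*)$]
\item $B\le A_i\le P$ for each $i$, the subgroup $B$ is normal in $P$, and $P/B$ is abelian;
\item $A_i/B\le\sum_{k\ne i}A_k/B$ for each $i$, where $P/B$ is written additively.
\end{enumerate}
\end{prop}

\begin{proof}
Choose full lattices $\hat L_e$ in $M_N(K)$ with $\hat L_e\cap\g=L_e$, and put $\hat L_i=g_i\hat L_{e(i)}g_i^{-1}$. Then $\hat L_i\cap\g=L_i$. Choose full lattices $\hat B$ and $\hat P$ with $\hat B\subseteq\hat L_i\subseteq\hat P$ for all $i$. For a large integer $m$, set
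\[
B=G\cap(1+\pi^m\hat B),\qquad A_e=G\cap(1+\pi^m\hat L_e),\qquad P=G\cap(1+\pi^m\hat P).
\]
Then $A_i=G\cap(1+\pi^m\hat L_i)$. When $m$ is large, the product of any two elements of $\pi^m\hat P$ lies in $\pi^m\hat B$. So all these sets are compact open subgroups, and
\[
\theta:P\to\hat P/\hat B,\qquad g\mapsto\pi^{-m}(g-1)+\hat B
\]
is a homomorphism with kernel $B$. This proves $(1)$. The subgroups shrink to $1$ as $m$ grows.

As $\bG$ is smooth, the implicit function theorem describes $G$ near $1$ as a graph $\{1+\xi+\psi(\xi)\}$. Here $\xi$ ranges over a neighbourhood of $0$ in $\g$, the map $\psi$ takes values in a linear complement of $\g$, and $\|\psi(\xi)\|=O(\|\xi\|^2)$. For large $m$, we thus have $\psi(\xi)\in\pi^m\hat B$ whenever $1+\xi+\psi(\xi)\in P$ or $\xi\in\pi^m\hat P$. It follows that $\theta(A_i)=(L_i+\hat B)/\hat B$, and $(2)$ follows from Lemma \ref{lattices}.
\end{proof}

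\section{Gluing polygons}\label{sec:glue}

We keep the notation of Section \ref{sec:sides}. The purpose of this section is to construct the finite set required by Lemma \ref{cocycle}.

\begin{prop}\label{finite}
For every neighbourhood $U$ of $1$ in $G$, there are a non-empty finite $\Sigma$-set $Y$ and a map $x:Y\to X$ such that $x(ye)\in x(y)\rho(e)U$ for all $y\in Y$ and all $e\in E\cup\{a,b\}$.
\end{prop}

Choose subgroups as in Proposition \ref{groups}, so small that $P\subseteq U_0$ and $A_e\rho(e)\subseteq\rho(e)U$ for all $e\in E$. Then choose a compact open subgroup $Q$ so small that:
\begin{enumerate}[label=$(\alph*)$]
\item $w_iQw_i^{-1}\le B$ for $0\le i\le n$;
\item $\rho(a)Q\,\rho(b)Q\,\rho(a)^{-1}Q\,\rho(b)^{-1}Q\subseteq Bw_n$;
\item $Q\rho(a)Q\subseteq\rho(a)U$ and $Q\rho(b)Q\subseteq\rho(b)U$.
\end{enumerate}
Condition $(b)$ can be met because $B$ is open and $w_n=\rho([a,b])$.

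Let $\Omega=X/Q$, whose elements we regard as subsets of $X$. Lemma \ref{hall} gives permutations $\alpha$ and $\beta$ of $\Omega$ for the elements $\rho(a)$ and $\rho(b)$. They satisfy
\begin{equation}\label{ab}
\omega\alpha^{\pm1}\subseteq\omega\rho(a)^{\pm1}Q,\qquad\omega\beta^{\pm1}\subseteq\omega\rho(b)^{\pm1}Q .
\end{equation}
Put $\kappa=[\alpha,\beta]$. By $(a)$, there are well-defined maps
\[
c_i:\Omega\to X/B,\qquad c_i(\omega)=\omega w_i^{-1}B\qquad(0\le i\le n).
\]
The fibre of $c_i$ over a $B$-orbit $O$ consists of the $Q$-orbits in $Ow_i$. Comparing measures, we see that all fibres of all the $c_i$ have the same size $D$. By $(b)$ and \eqref{ab},
\begin{equation}\label{close}
c_n(\omega\kappa)=c_0(\omega)\qquad(\omega\in\Omega).
\end{equation}

The abelian group $P/B$ acts freely on $X/B$. We call a pair $(\omega,\omega')\in\Omega^2$ \emph{$i$-admissible} if $c_{i-1}(\omega)$ and $c_i(\omega')$ lie in the same orbit of $A_i/B$. A \emph{face} is a tuple $(\omega_0,\dots,\omega_n)\in\Omega^{n+1}$ such that $\omega_n=\omega_0\kappa$ and $(\omega_{i-1},\omega_i)$ is $i$-admissible for $1\le i\le n$. Let $\Phi$ be the set of faces.

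\begin{lem}\label{count}
For each $i$, every $i$-admissible pair occurs as $(\omega_{i-1},\omega_i)$ in the same positive number of faces. Moreover, every element of $\Omega$ occurs as $\omega_0$ in the same number of faces.
\end{lem}

\begin{proof}
A face determines unique elements $\zeta_k\in A_k/B$ with $c_k(\omega_k)=c_{k-1}(\omega_{k-1})\zeta_k$. By \eqref{close} and freeness, $\zeta_1+\dots+\zeta_n=0$.

An $i$-admissible pair determines $\zeta_i$. To complete the pair to a face, we first choose $\zeta_k\in A_k/B$, for $k\ne i$, with
\[
\sum_{k\ne i}\zeta_k=-\zeta_i .
\]
By Proposition \ref{groups} $(2)$, this equation has a solution. Its solutions form a coset of the kernel of a homomorphism, so their number does not depend on $\zeta_i$. Each solution determines all the classes $c_k(\omega_k)$. Since $\omega_0$ and $\omega_n$ determine each other, compatibly with \eqref{close}, there remain $n-2$ entries to be chosen freely within their classes. This can be done in $D^{n-2}$ ways, which proves the first statement.

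The second statement follows, since every $\omega$ is the first entry of exactly $D\,[A_1:B]$ pairs which are $1$-admissible.
\end{proof}

The two sides which carry a given generator have the same admissible pairs, in the following sense. For $e\in E$, let
\[
\mathcal E_e=\{(\omega,\omega')\in\Omega^2:\omega'\subseteq\omega A_e\rho(e)\}.
\]

\begin{lem}\label{same}
If $l_i=e$, then $(\omega,\omega')$ is $i$-admissible if and only if $(\omega,\omega')\in\mathcal E_e$. If $l_i=e^{-1}$, then $(\omega,\omega')$ is $i$-admissible if and only if $(\omega',\omega)\in\mathcal E_e$.
\end{lem}

\begin{proof}
The pair is $i$-admissible when the two $A_i$-orbits $\omega w_{i-1}^{-1}A_i$ and $\omega'w_i^{-1}A_i$ coincide. If $l_i=e$, then the first orbit is $\omega A_ew_{i-1}^{-1}$. The condition is then $\omega'\subseteq\omega A_ew_{i-1}^{-1}w_i=\omega A_e\rho(e)$. If $l_i=e^{-1}$, then the second orbit is $\omega'A_ew_i^{-1}$. The condition is then $\omega\subseteq\omega'A_ew_i^{-1}w_{i-1}=\omega'A_e\rho(e)$.
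\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
Take one copy of our polygon for each face $(\omega_0,\dots,\omega_n)$, and label its corner $k$ by $\omega_k$. Let $e\in E$, with $l_i=e$ and $l_{i'}=e^{-1}$. By Lemmas \ref{count} and \ref{same}, each pair in $\mathcal E_e$ occurs exactly $|\Phi|/|\mathcal E_e|$ times as $(\omega_{i-1},\omega_i)$, and exactly as many times as $(\omega_{i'},\omega_{i'-1})$. We can therefore glue the sides numbered $i$ bijectively to the sides numbered $i'$, reversing direction, so that the labels of identified corners agree. We do this for every $e\in E$.

The same side pairings applied to a single polygon give a surface of genus $h$ with one boundary component. All the corners are identified to one point, and this point lies on the boundary. Indeed, the pairings link the corners in the single path
\[
0,\ 3,\ 2,\ 1,\ 4,\ 7,\ 6,\ 5,\ 8,\ \dots,\ n .
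\]
So each vertex of the surface glued from $\Phi$ contains exactly one corner with each number, and this surface is an unbranched cover of the surface of genus $h$.

Let $Y$ be its set of vertices. The free group on $E$ acts on $Y$ by following edges, and the labels give a map $p:Y\to\Omega$. By construction,
\begin{equation}\label{edges}
(p(y),p(ye))\in\mathcal E_e\qquad(y\in Y,\ e\in E).
\end{equation}
Let $\nu$ be the permutation of $Y$ induced by $l_1\cdots l_n$. It takes corner $0$ of each polygon to corner $n$ of the same polygon, so $p(y\nu)=p(y)\kappa$. The fibre of $p$ over $\omega$ is in bijection with the set of faces with $\omega_0=\omega$. By Lemma \ref{count}, all fibres have the same size.

Replace $Y$ by two copies of itself, and let $a$ and $b$ act by the permutations $\tilde\alpha$ and $\tilde\beta$ of Lemma \ref{lift}. The relation \eqref{rel} holds, so $Y$ is a $\Sigma$-set. Choose a point $x(y)\in p(y)$ for each $y$.

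Let $e\in E$. By $(a)$ we have $Q\le A_e$, so \eqref{edges} gives $x(ye)\in x(y)A_e\rho(e)\subseteq x(y)\rho(e)U$. For the generators $a$ and $b$, the required inclusion follows from \eqref{ab} and $(c)$.
\end{proof}

\section{The pentagon group and its action on $K^{10}$}\label{sec:pentagon}

Let $W$ be the group generated by the reflections in the sides of a right-angled hyperbolic pentagon. It has generating set $R=\{r_i:i\in\mathbb Z/5\}$ and defining relations $r_i^2=(r_ir_{i+1})^2=1$. We call $r_i$ and $r_{i+1}$ \emph{adjacent}, and write $\ell$ for word length. The commutator subgroup $[W,W]$ has index $32$, is torsion-free and preserves orientation, so it is a surface group.

Let $\mathcal C$ be the collection of the ten sets $\{r_i\}$ and $\{r_i,r_{i+1}\}$. For $I\in\mathcal C$ and $r\in R\setminus I$, put
\[
I*r=\{r\}\cup\{r'\in I:r'\text{ is adjacent to }r\}.
\]
We use the following consequence of Tits' solution of the word problem; see \cite{D}. For $w\neq1$, the descent set $I(w)=\{r\in R:\ell(wr)<\ell(w)\}$ belongs to $\mathcal C$, and $I(wr)=I(w)*r$ whenever $r\notin I(w)$.

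Give the space of row vectors $K^{10}$ a basis $(\mathbf e_I)_{I\in\mathcal C}$, and define
\begin{equation}\label{rep}
\mathbf e_I\,\rho_0(r)=
\begin{cases}
-\mathbf e_I&\text{if }r\in I,\\
\mathbf e_I+\pi^{-1}\mathbf e_{I*r}&\text{if }r\notin I.
\end{cases}
\end{equation}
This has the shape of a $W$-graph representation in the sense of Kazhdan and Lusztig \cite{KL}. The graph is the automaton which recognises reduced words.

\begin{lem}
Formula \eqref{rep} defines a homomorphism $\rho_0:W\to\GL_{10}(K)$.
\end{lem}

\begin{proof}
Each $\rho_0(r)$ has square $1$, since $r\in I*r$. Let $r$ and $r'$ be adjacent. We check that $\rho_0(r)\rho_0(r')$ and $\rho_0(r')\rho_0(r)$ agree on $\mathbf e_I$.

If $r,r'\in I$, then both products fix $\mathbf e_I$. If $r\in I$ and $r'\notin I$, then $r\in I*r'$, and both products give $-\mathbf e_I-\pi^{-1}\mathbf e_{I*r'}$. The case with $r$ and $r'$ interchanged is the same. If $r,r'\notin I$, then $(I*r)*r'=(I*r')*r=\{r,r'\}$, and both products give
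\[
\mathbf e_I+\pi^{-1}\mathbf e_{I*r}+\pi^{-1}\mathbf e_{I*r'}+\pi^{-2}\mathbf e_{\{r,r'\}}.\qedhere
\]
\end{proof}

We call a homomorphism $\tau:\GL_{10}\to\GL_d$ \emph{standard} if $\tau(g)$ is block diagonal, the first block is $g$, and each other block is $g$, the inverse transpose of $g$, or an identity matrix. The norm of a matrix is the largest absolute value of an entry.

\begin{prop}\label{stable}
Let $\tau$ be standard and let $U=1+\pi M_d(\oo)$. If $f:W\to\GL_d(K)$ is an $(R,U)$-perturbation of $\tau\rho_0$, then
\[
\|f(1)^{-1}f(w)\|=q^{\ell(w)}\qquad(w\in W).
\]
\end{prop}

\begin{proof}
For $r\in R$, the matrix $\pi\,\tau\rho_0(r)$ has entries in $\oo$, because the inverse transpose of the involution $\rho_0(r)$ is its transpose. By \eqref{rep}, its reduction modulo $\pi$ sends the vector $\mathbf e_I$ of the first block to $\mathbf e_{I*r}$ whenever $r\notin I$.

Let $w=y_1\cdots y_k$ be a reduced word in $R$. Then
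\[
\pi^kf(1)^{-1}f(w)=\prod_{j=1}^k\pi\,\tau\rho_0(y_j)\,u_j
\]
for some $u_j\in U$, so this matrix has entries in $\oo$. The element $w^{-1}$ has at most two descents, so there is $y_0\in R$ for which $y_0y_1\cdots y_k$ is reduced. Put $I_j=I(y_0\cdots y_j)$. Then $y_j\notin I_{j-1}$ and $I_j=I_{j-1}*y_j$. Each $u_j$ reduces to the identity, so the reduction of the product sends $\mathbf e_{I_0}$ to $\mathbf e_{I_k}\ne0$. The product therefore has norm exactly $1$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{perturb}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{perturb}]
The group $\Sigma$ has a subgroup $\Sigma_1$ of finite index and of genus $h+1$, where $h\ge\max\{1,\dim\bG\}$. Give $\Sigma_1$ the marking from Lemma \ref{lattices}, and let $S_1=E\cup\{a,b\}$. By Proposition \ref{finite} and Lemma \ref{cocycle}, for every sufficiently small $U_1$ there is an $(S_1,U_1)$-perturbation of $\rho|_{\Sigma_1}$ which is virtually in $\Lambda$. The theorem now follows from Lemma \ref{extend}.
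\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Lambda$ be a cocompact lattice in $\bG(K)$. It is finitely generated, as it acts properly and cocompactly on the Bruhat--Tits building.

We first reduce to the case where $\bG$ is simply connected. Let $\tilde\bG\to\bG$ be the simply connected cover. The map $\tilde\bG(K)\to\bG(K)$ is proper, its kernel is finite, and its image is a closed normal subgroup with abelian torsion quotient \cite[I.2.3.4]{M}. So a subgroup of finite index in $\Lambda$ lies in the image, and its preimage $\tilde\Lambda$ is a cocompact lattice in $\tilde\bG(K)$. The map $\tilde\Lambda\to\Lambda$ is a quasi-isometry, and is injective on torsion-free subgroups. We may thus assume that $\bG=\tilde\bG$.

Exceptional groups have rank at most $8$. By the classification of simple groups \cite{Ti}, one of the following therefore holds:
\begin{itemize}
\item $\bG=\SL_m(\mathcal D)$ for a central division algebra $\mathcal D$ over $K$, with $m\ge10$;
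\item $\bG$ is the simply connected cover of the special isometry group of a non-degenerate quadratic, alternating, hermitian or skew-hermitian form of Witt index at least $10$.
\end{itemize}
Let $\sigma:\bG\to\GL_d$ be the action on the natural module, viewed as a vector space over $K$. In the first case, let $\iota:\SL_{10}\to\bG$ be the embedding in the upper left corner. In the second case, let $\SL_{10}$ act on the sum of ten orthogonal hyperbolic planes, preserving two complementary isotropic subspaces. This action lifts to a homomorphism $\iota:\SL_{10}\to\bG$, since $\SL_{10}$ is simply connected. In both cases, for a suitable basis, $\sigma\iota$ is the restriction of a standard homomorphism $\tau$.

Let $\Sigma=[W,W]$, with a finite generating set $S$. As $\rho_0(\Sigma)\le\SL_{10}(K)$, we can define $\rho=\iota\rho_0:\Sigma\to\bG(K)$. By Theorem \ref{perturb}, for every $U$ there is an $(S,U)$-perturbation $f$ of $\rho$ which is virtually in $\Lambda$. Let $\varphi:\Sigma_0\to\Lambda$ be the associated homomorphism.

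If $U$ is small enough, then Lemma \ref{extend} extends $\sigma f$ to an $(R,1+\pi M_d(\oo))$-perturbation of $\tau\rho_0:W\to\GL_d(K)$. Since $f(\delta)=\varphi(\delta)f(1)$, Proposition \ref{stable} gives
\begin{equation}\label{norm}
\big\|\sigma\big(f(1)^{-1}\varphi(\delta)f(1)\big)\big\|=q^{\ell(\delta)}\qquad(\delta\in\Sigma_0).
\end{equation}
In particular $\varphi$ is injective, so $\varphi(\Sigma_0)$ is a surface subgroup of $\Lambda$.

Finally, the function $\lambda\mapsto\log\|\sigma(f(1)^{-1}\lambda f(1))\|$ is subadditive on $\Lambda$, and so is at most a constant multiple of word length in $\Lambda$. Since $\Sigma_0$ has finite index in $W$, its word length is comparable to $\ell$. Hence \eqref{norm} shows that $\varphi(\Sigma_0)$ is undistorted in $\Lambda$.
\end{proof}

\section{Examples for Theorem \ref{main}}\label{sec:examples}

We end with two families of lattices to which Theorem \ref{main} applies, and a comparison with rank one.

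\underline{Orthogonal groups}: Let $p$ be an odd prime, and let $\Lambda$ be the group of $m\times m$ orthogonal matrices with determinant $1$ and entries in $\mathbb Z[1/p]$. The form $x_1^2+\dots+x_m^2$ is definite over $\mathbb R$, so $\Lambda$ is a cocompact lattice in its special orthogonal group over $\mathbb Q_p$. Over $\mathbb Q_p$ the form has Witt index at least $(m-2)/2$. Hence $\Lambda$ contains an undistorted surface group for every $m\ge22$.

\underline{Division algebras}: Cartwright and Steger \cite{CSt} construct lattices in $\PGL_d(\mathbb F_q((t)))$ which act simply transitively on the vertices of the building. They come from division algebras of degree $d$ over a global function field, and they contain surface groups for all $d\ge10$ and all $q$. If $d$ is prime, then every proper subalgebra containing the centre is commutative. The surface group then generates the whole algebra, and so acts absolutely irreducibly. This is so although the representation which we perturbed lies in a $10\times10$ block.

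\underline{Rank one}: Theorem \ref{perturb} also applies to cocompact lattices in $\SL_2(K)$. These are virtually free, so the homomorphisms $\varphi$ which it produces are never injective. Thus no homomorphism from a surface group to $\SL_2(K)$ stays injective under all small perturbations on subgroups of finite index. Conversely, in any group $\bG(K)$, one homomorphism which does stay injective gives a surface subgroup in every cocompact lattice.

\end{document}
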